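\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\def\ZZ{\mathbb Z}\def\RR{\mathbb R}\def\FF{\mathbb F}
\def\Pc{\mathcal P}\def\Bc{\mathcal B}\def\Fc{\mathcal F}\def\Lc{\mathcal L}\def\Tc{\mathcal T}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[$\gamma$-positivity of Gorenstein polytopes]{$\gamma$-positivity of Gorenstein lattice polytopes with flag unimodular triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $h^*$-polynomial of every Gorenstein lattice polytope with a flag unimodular triangulation is $\gamma$-positive. This settles a conjecture of Ferroni and Higashitani, and the triangulation need not be regular. The proof starts from a decomposition of the $h^*$-polynomial into $h$-polynomials of links of interior faces, all with the same center of symmetry. These links are flag spheres, and we prove that their $h$-polynomials are $\gamma$-positive by a vanishing theorem over a division ring of characteristic two. Applications include interior polynomials of chordal bipartite graphs, stable set polytopes and flow polytopes.
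\end{abstract}

\maketitle

\section*{Introduction}

A lattice polytope $\Pc\subset\RR^d$ of dimension $d$ is \emph{Gorenstein of index $r$} if $r\Pc$ is a lattice translate of a reflexive polytope. Its $h^*$-polynomial, defined by
\[
\sum_{k\ge0}|k\Pc\cap\ZZ^d|\,x^k=\frac{h^*(\Pc,x)}{(1-x)^{d+1}},
\]
is then palindromic of degree $s=d+1-r$. Conversely, a palindromic $h^*$-polynomial forces $\Pc$ to be Gorenstein. A palindromic polynomial of degree $s$ has a unique expansion $\sum_j\gamma_jx^j(1+x)^{s-2j}$, and it is \emph{$\gamma$-positive} if all $\gamma_j\ge0$. This property is stronger than unimodality.

Bruns and R\"omer \cite{BR} proved that a Gorenstein polytope with a regular unimodular triangulation has a unimodal $h^*$-polynomial. On the other hand, $\gamma$-positivity has been established family by family. Br\"and\'en \cite{Br} proved it for order polytopes of graded posets. Ohsugi and Tsuchiya \cite{OT} proved it for the reflexive polytopes $\Bc_G$ of bipartite graphs $G$, by means of interior polynomials. They also showed that $\Bc_G$ has a flag regular unimodular triangulation exactly when $G$ is chordal bipartite. Here a simplicial complex is \emph{flag} if every set of pairwise adjacent vertices is a face. Reflexivity and a regular unimodular triangulation are not enough in general: Ferroni \cite{Fe1} found symmetric edge polytopes which are not $\gamma$-positive.

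Ferroni and Higashitani \cite{FH} conjectured that every Gorenstein polytope with a \emph{flag} regular unimodular triangulation is $\gamma$-positive; see \cite{OT2} for recent work around this conjecture. Our main result proves it, without assuming regularity.

\begin{Theorem}\label{main}
Let $\Pc$ be a Gorenstein lattice polytope with a flag unimodular triangulation. Then $h^*(\Pc,x)$ is $\gamma$-positive. In particular, this holds if the toric ideal of a Gorenstein polytope $\Pc$ has a squarefree quadratic initial ideal and the lattice points of $\Pc$ affinely generate the lattice.
\end{Theorem}

The conjecture was motivated by Gal's conjecture \cite{Gal} that the $h$-polynomial of a flag sphere is $\gamma$-positive. However, a triangulation of $\Pc$ is a ball. Bruns and R\"omer replace it by a sphere, but their construction does not ensure that this sphere is flag. We use many spheres instead of one. Let $g\in\ZZ^{d+1}$ be the point whose first $d$ coordinates give the interior lattice point of $r\Pc$ and whose last coordinate is $r$. For a unimodular triangulation $\Delta$ of $\Pc$ and $k\ge0$, set
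\[
\Tc_k=\Bigl\{\tau\in\Delta:\ |\tau|=r+2k,\ \ \sum_{v\in\tau}(v,1)\equiv g\pmod{2\ZZ^{d+1}}\Bigr\}.
\]

\begin{Theorem}\label{decomp}
Let $\Pc$ be a Gorenstein polytope and $\Delta$ any unimodular triangulation of $\Pc$. Then the link of each $\tau\in\Tc_k$ is a sphere of dimension $s-2k-1$, and
\[
h^*(\Pc,x)=\sum_{k\ge0}x^k\sum_{\tau\in\Tc_k}h(\lk\tau,x).
\]
\end{Theorem}

All summands have the same center of symmetry, and links in a flag complex are flag. What remains is Gal's inequality for these links. We know of no published proof, so we give a complete one in the following form.

\begin{Theorem}\label{sphere}
The $h$-polynomial of a flag $\FF_2$-homology sphere is $\gamma$-positive.
\end{Theorem}

Theorem \ref{sphere} is known in dimension at most four by \cite{DO,Gal} and for barycentric subdivisions by \cite{Ka}. For the last coefficient it is the inequality conjectured by Charney and Davis \cite{CD}.

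Several earlier ideas enter the proofs. Theorem \ref{decomp} is a relative of the formula of Betke and McMullen \cite{BM}, and of Br\"and\'en's decomposition for sign-graded posets \cite{Br}. The plan of deducing the Charney--Davis inequality from a vanishing theorem for right-angled Coxeter groups is due to Davis and Okun \cite{DO}. Its version with division ring coefficients in characteristic two is studied by Avramidi, Okun and Schreve \cite{AOS}. Our vanishing proof uses the squaring construction of Smith and Steenrod. Squares in characteristic two are also central in the work of Papadakis and Petrotou \cite{PP} on the $g$-conjecture. The last step, which realizes each coefficient as the dimension of a stalk, is modeled on Karu's treatment of the $cd$-index \cite{Ka}.

We prove Theorem \ref{decomp} in Section \ref{sec:dec}. Section \ref{sec:div} provides the division rings, and Section \ref{sec:van} proves the vanishing theorem. In Section \ref{sec:gamma} we prove Theorems \ref{sphere} and \ref{main}, and give applications (Corollary \ref{appl}).

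\section{A key decomposition of $h^*$-polynomials}\label{sec:dec}

In this section, we prove Theorem \ref{decomp}. We first fix notation. Simplicial complexes contain the empty face. The \emph{link} and the \emph{star} of a face $\sigma$ of $\Sigma$ are
\[
\lk\sigma=\{\rho:\rho\cap\sigma=\emptyset,\ \rho\cup\sigma\in\Sigma\},\qquad
\st\sigma=\{\rho:\rho\cup\sigma\in\Sigma\}.
\]
If $\dim\Sigma=q-1$, then $h(\Sigma,x)=\sum_{\sigma\in\Sigma}x^{|\sigma|}(1-x)^{q-|\sigma|}$. The monomials whose support is a face form a basis of the Stanley--Reisner ring $K[\Sigma]$, and their generating function is $h(\Sigma,x)/(1-x)^q$. The link and the star of a face have the same $h$-polynomial.

\begin{proof}[Proof of Theorem \ref{decomp}]
We may assume $d\ge1$. Identify each lattice point $v$ of $\Pc$ with $(v,1)$. Let $C\subset\RR^{d+1}$ be the cone spanned by these points, and grade $\ZZ^{d+1}$ by the last coordinate. Let $\lambda_1,\dots,\lambda_l$ be the primitive integral linear forms which are nonnegative on $C$ and define its facets. The Gorenstein condition says that $\lambda_i(g)=1$ for all $i$.

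For $m\in\ZZ^{d+1}$, we have $\lambda_i(2m+g)=2\lambda_i(m)+1$. This is nonnegative if and only if $\lambda_i(m)\ge0$. Hence $m\mapsto 2m+g$ is a bijection from $C\cap\ZZ^{d+1}$ onto
\[
C_g=\{u\in C\cap\ZZ^{d+1}:u\equiv g\pmod{2\ZZ^{d+1}}\}.
\]
Therefore
\begin{equation}\label{first}
\sum_{u\in C_g}x^{\deg u}=\frac{x^r\,h^*(\Pc,x^2)}{(1-x^2)^{d+1}}.
\end{equation}

We now count $C_g$ by using $\Delta$. Since $\Delta$ is unimodular, each lattice point of $C$ is uniquely of the form $u=\sum_va_vv$, where the $a_v$ are nonnegative integers and $\{v:a_v>0\}\in\Delta$. Let $\tau=\{v:a_v\text{ is odd}\}$ and $u_\tau=\sum_{v\in\tau}v$. Then $u\in C_g$ if and only if $u_\tau\in C_g$. The points $u$ with a given $\tau$ are the points $u_\tau+2\sum_vb_vv$, where the support of $(b_v)$ belongs to $\st\tau$. Thus
\begin{equation}\label{second}
\sum_{u\in C_g}x^{\deg u}=\sum_{\tau\,:\,u_\tau\in C_g}\frac{x^{|\tau|}\,h(\lk\tau,x^2)}{(1-x^2)^{d+1}}.
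\end{equation}
If $u_\tau\in C_g$, then $u_\tau=2m+g$ with $m\in C\cap\ZZ^{d+1}$. Hence $\tau\in\Tc_k$ for $k=\deg m\ge0$. Comparing \eqref{first} and \eqref{second} gives the formula.

Finally, let $\tau\in\Tc_k$. Every $\lambda_i(u_\tau)$ is odd, hence nonzero, so $\tau$ lies in no facet of $\Pc$. Therefore $\lk\tau$ is a sphere, of dimension $d-|\tau|=s-2k-1$.
\end{proof}

\begin{Example}
Let $G$ be a single edge, so that $\Bc_G=[-1,1]^2$ and $g=(0,0,1)$. Triangulate the square by the coordinate axes and the four segments joining $(\pm1,0)$ to $(0,\pm1)$. This triangulation is flag and unimodular, and it is not a cone over its boundary. The set $\Tc_0$ consists of the origin, whose link is a $4$-cycle. The set $\Tc_1$ consists of the four corner triangles. Hence $h^*(\Bc_G,x)=(1+x)^2+4x$, in agreement with \cite{OT}.
\end{Example}

\section{Division rings arising from right-angled Coxeter groups}\label{sec:div}

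From now on, $K$ is an algebraic closure of $\FF_2$, and $\otimes$ means $\otimes_K$.

Let $G$ be a group with a \emph{bi-order}, that is, a total order invariant under left and right multiplication. The formal series $\sum a_gg$ with $a_g\in K$ and well-ordered support form a division ring $K((G))$. The same is true for skew series with coefficients in a division ring on which $G$ acts \cite{Ne}. Products are defined because, for well-ordered $A,B\subset G$, each element has finitely many factorizations $ab$ with $a\in A$ and $b\in B$. Let $D(G)$ be the smallest division subring of $K((G))$ containing the group algebra $KG$.

\begin{Proposition}[Hughes \cite{Hu}; see also \cite{DHS}]\label{hughes}
Up to an isomorphism fixing $KG$, the division ring $D(G)$ does not depend on the bi-order.
\end{Proposition}

Consequently, every automorphism of $G$ extends to an automorphism of $D(G)$, and $g\mapsto g^{-1}$ extends to an anti-automorphism. For a subgroup $H$ we have $D(H)\subset D(G)$.

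A group is \emph{poly-free} if it has a finite subnormal series with free factors. In that case every $KG$-module has finite projective dimension. For free groups, the next statement follows from \cite{Le,BD}. We give a direct proof.

\begin{Proposition}\label{tor}
Let $G$ be a bi-orderable poly-free group and $D=D(G)$. Then $D\otimes_{KG}D=D$ and $\Tor^{KG}_i(D,D)=0$ for all $i>0$.
\end{Proposition}

\begin{proof}
The elements $a\in D$ with $a\otimes1=1\otimes a$ in $D\otimes_{KG}D$ form a division subring containing $KG$. This proves the first assertion.

We prove the second by induction on the length of the series. Write $G=N\rtimes F$, where $F$ is free and $N$ has a shorter series, and set $E=D(N)$. Restrict a bi-order of $G$ to $N$, and choose a bi-order of $F$. Declare an element of $G$ positive if its image in $F$ is positive, or if it is a positive element of $N$. This is a bi-order, and by Proposition \ref{hughes} we may use it to construct $D$. The skew series over $F$ with coefficients in $E$ form a division subring of $K((G))$ containing $KG$. Hence each $a\in D$ is a series $\sum_{f\in F}a^{(f)}$, with $a^{(f)}\in Ef=fE$ and with well-ordered support in $F$.

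We have $\Tor_i^{KG}(D,D)=H_i(G;D\otimes D)$, where $g(a\otimes b)=ag^{-1}\otimes gb$. As a left or right $KN$-module, $D$ is a direct sum of copies of $E$. By induction, $H_j(N;D\otimes D)$ vanishes for $j>0$ and equals $M=D\otimes_ED$ for $j=0$. The Hochschild--Serre spectral sequence gives
\[
\Tor^{KG}_i(D,D)=H_i(F;M).
\]
This vanishes for $i\ge2$. If $Y$ is a basis of $F$, then $H_1(F;M)$ is the kernel of
\begin{equation}\label{tree}
\bigoplus_{y\in Y}M\longrightarrow M,\qquad (m_y)\longmapsto\sum_y(y-1)m_y.
\end{equation}
The map \eqref{tree} is injective when $M$ is replaced by a free $KF$-module. It is therefore injective for every submodule of a product of free modules, and it suffices to embed $M$ in such a product.

For $c\in F$, define
\[
\phi_c:M\longrightarrow KF\otimes Ec,\qquad
a\otimes b\longmapsto\sum_{h\in F}h\otimes a^{(ch^{-1})}b^{(h)}.
\]
The sum is finite because the supports of $a$ and $b$ are well-ordered. The map is $F$-equivariant, where $F$ acts on the factor $KF$ only. Suppose that all $\phi_c$ vanish on $\sum_ia_i\otimes b_i$, where the $b_i$ are left linearly independent over $E$. Then $\sum_ia_i^{(f)}b_i^{(h)}=0$ for all $f,h\in F$, so $\sum_i(f^{-1}a_i^{(f)})b_i=0$ for all $f$. Hence every $a_i$ is zero, and $(\phi_c)_{c\in F}$ is the required embedding.
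\end{proof}

Let $\Sigma$ be a flag complex on $[n]$. Its \emph{right-angled Coxeter group} $W$ has generators $s_1,\dots,s_n$, with relations $s_v^2=1$ and $s_us_v=s_vs_u$ for the edges $\{u,v\}$. From now on $G$ denotes the kernel of the abelianization $W\to\FF_2^n$. The following fact is standard; compare \cite{CW}.

\begin{Lemma}\label{group}
The group $G$ is bi-orderable and poly-free.
\end{Lemma}

\begin{proof}
Let $A$ be the right-angled Artin group with generators $a_1,\dots,a_n$ and relations $a_ua_v=a_va_u$ for the edges of $\Sigma$. Let the basis vector $e_v\in\FF_2^n$ invert $a_v$ and fix the other generators. Then $s_v\mapsto(a_v,e_v)$ defines a homomorphism $W\to A\rtimes\FF_2^n$, which maps $G$ into $A$. It sends a reduced word $s_{v_1}\cdots s_{v_l}$ to an element with first component $a_{v_1}^{\pm1}\cdots a_{v_l}^{\pm1}$. No two letters with the same index can be brought together by commutations. By the normal form theorem for graph products \cite{Gr}, this component is nontrivial if $l>0$. Hence $G$ embeds in $A$. The group $A$ is bi-orderable \cite{DT} and poly-free \cite{HS}, and both properties pass to subgroups.
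\end{proof}

Set $U=KW$ and $y_v=1+s_v$. Since $K$ has characteristic two,
\begin{equation}\label{U}
U=K\langle y_1,\dots,y_n\rangle\big/\bigl(y_v^2\ (v\in[n]),\ \ y_uy_v+y_vy_u\ (\{u,v\}\text{ an edge})\bigr).
\end{equation}
For a face $\sigma$, write $y_\sigma=\prod_{v\in\sigma}y_v$.

We call a left $U$-module $V$ \emph{admissible} (for $\Sigma$) if it has a decomposition $V=\bigoplus_{\varepsilon\in\FF_2^n}V_\varepsilon$ such that $s_vV_\varepsilon=V_{\varepsilon+e_v}$ and the $KG$-module structure of each $V_\varepsilon$ extends to $D(G)$. In this case $V\cong KW\otimes_{KG}V_0$.

\begin{Example}\label{basic}
Let $D=D(G)$. The module $V=KW\otimes_{KG}D$ is admissible, because conjugation by an element of $W$ extends from $G$ to $D$. It is also a right $D$-vector space of dimension $2^n$, and the two actions commute.
\end{Example}

Since $\Sigma$ is flag, the link and the star of a face are induced subcomplexes. Their Coxeter groups are the subgroups of $W$ generated by their vertices.

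\begin{Lemma}\label{link}
Let $V$ be admissible and $\sigma\in\Sigma$. Then $V$ is free over the subalgebra $K[y_v:v\in\sigma]/(y_v^2)$, and $y_\sigma V$ is admissible for $\lk\sigma$. In Example \ref{basic}, we have $\dim_Dy_\sigma V=2^{n-|\sigma|}$.
\end{Lemma}

\begin{proof}
Let $V'$ be the sum of the $V_\varepsilon$ such that $\varepsilon_v=0$ for all $v\in\sigma$. The translates of $V'$ under the group $\langle s_v:v\in\sigma\rangle\cong\FF_2^\sigma$ form a direct sum decomposition of $V$. Hence $V$ is free over the group algebra, and $y_\sigma:V'\to y_\sigma V$ is bijective. This bijection commutes with $s_u$ for the vertices $u$ of $\lk\sigma$. Grade $V'$ by the restriction of $\varepsilon$ to these vertices. The commutator subgroup $G'$ of the Coxeter group of $\lk\sigma$ lies in $G$, so $D(G')\subset D(G)$ acts on each graded piece.
\end{proof}

\section{A vanishing theorem for flag spheres}\label{sec:van}

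For a flag complex $\Sigma$ and a left $U$-module $V$, let $C(\Sigma,V)$ be the cochain complex $K[\Sigma]\otimes V$, graded by the degree in $K[\Sigma]$, with differential
\[
\partial=\sum_vx_v\otimes y_v.
\]
By \eqref{U}, we have $\partial^2=0$. Write $H^j(\Sigma,V)$ for the cohomology.

An \emph{$\FF_2$-homology $(q-1)$-sphere} is a complex in which the link of every face $\sigma$, including $\sigma=\emptyset$, has dimension $q-1-|\sigma|$ and the $\FF_2$-homology of a sphere of that dimension. In this section, we prove the following.

\begin{Theorem}\label{vanish}
Let $\Sigma$ be a flag $\FF_2$-homology $(q-1)$-sphere and $V$ an admissible module. Then $H^j(\Sigma,V)=0$ whenever $2j<q$.
\end{Theorem}

The idea is that the square of a cocycle of degree $j$ lies in a complex which is exact in all degrees below $q$. We need three lemmas.

\begin{Lemma}\label{reduce}
Let $\Sigma$ be a flag complex and $V$ an admissible module.
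\begin{itemize}
\item[(a)] For $\sigma\in\Sigma$, we have $H^j(\st\sigma,V)\cong H^j(\lk\sigma,y_\sigma V)$.
\item[(b)] Write $x_\sigma=\prod_{v\in\sigma}x_v$. The inclusion of the subcomplex $\bigoplus_{\sigma\in\Sigma}x_\sigma\otimes y_\sigma V$ into $C(\Sigma,V)$ is a quasi-isomorphism.
\end{itemize}
\end{Lemma}

\begin{proof}
Consider $K[x_v:v\in\sigma]\otimes V$ with differential $\sum_{v\in\sigma}x_v\otimes y_v$. By Lemma \ref{link}, it is a direct sum of tensor products of copies of
\[
K[y]/(y^2)\xrightarrow{\ y\ }K[y]/(y^2)\xrightarrow{\ y\ }\cdots.
\]
Hence its cohomology is $y_\sigma V$, in degree zero.

For (a), use $K[\st\sigma]=K[\lk\sigma]\otimes K[x_v:v\in\sigma]$, and filter the inclusion $C(\lk\sigma,y_\sigma V)\subset C(\st\sigma,V)$ by the degree in $K[\lk\sigma]$. For (b), filter by the size of the support of a monomial. Both filtrations are finite in each degree. By the first paragraph, both inclusions are quasi-isomorphisms on the graded pieces.
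\end{proof}

The presentation \eqref{U} shows that $U$ is a Hopf algebra in which each $y_v$ is primitive. We use this structure, rather than the usual one of a group algebra, and let $y_v$ act on $V\otimes V$ by $y_v\otimes1+1\otimes y_v$. The antipode is the anti-automorphism fixing each $y_v$. It sends $w\in W$ to $w^{-1}$.

\begin{Lemma}\label{square}
Under the assumptions of Theorem \ref{vanish}, we have $H^j(\Sigma,V\otimes V)=0$ for all $j<q$.
\end{Lemma}

\begin{proof}
The ring $R=K[\Sigma]$ is Koszul \cite{Fr}. By \eqref{U}, its quadratic dual is $U$, graded by $\deg y_v=1$. Applying $\operatorname{Hom}_R(-,R)$ to the Koszul resolution of $K$ gives $C(\Sigma,U)$; see \cite[Chapter 2]{PoPo}. Thus the cohomology of $C(\Sigma,U)$ is $\Ext_R(K,R)$, where $R_j\otimes U_i$ has homological degree $i$ and internal degree $j-i$.

Since $\Sigma$ is a homology sphere, $R$ is Gorenstein of dimension $q$ and has $a$-invariant $0$ \cite[Section II.5]{St}. Hence $\Ext_R(K,R)$ is one-dimensional and lies in homological degree $q$ and internal degree $0$. In other words, $H^j(\Sigma,U)=0$ for $j\ne q$, and $H^q(\Sigma,U)$ is the trivial right $U$-module $K$. It follows that, for every projective $U$-module $Q$,
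\begin{equation}\label{proj}
H^j(\Sigma,Q)=0\quad(j\neq q),\qquad H^q(\Sigma,Q)\cong K\otimes_UQ,
\end{equation}
naturally in $Q$.

Since $V\cong KW\otimes_{KG}V_0$ and $G$ is poly-free, $V$ has a finite projective resolution $P_\bullet$. As $U$ is a Hopf algebra, $P_\bullet\otimes V$ is a finite projective resolution of $V\otimes V$. Moreover, $K\otimes_U(P_\bullet\otimes V)\cong V^{\rm op}\otimes_UP_\bullet$, where $V^{\rm op}$ is $V$ with the right action $a\cdot w=w^{-1}a$. Applying \eqref{proj} to the double complex $C(\Sigma,P_\bullet\otimes V)$, we obtain
\[
H^j(\Sigma,V\otimes V)\cong\Tor^U_{q-j}(V^{\rm op},V)\cong\Tor^{KG}_{q-j}(V^{\rm op},V_0).
\]
Inversion extends to an anti-automorphism of $D(G)$, so $V^{\rm op}$ is a right $D(G)$-vector space. Also $V_0$ is a left $D(G)$-vector space. By Lemma \ref{group} and Proposition \ref{tor}, the last group vanishes for $j<q$.
\end{proof}

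Let $(X,\partial)$ be a cochain complex of $K$-vector spaces in nonnegative degrees, with an involution $\iota$ commuting with $\partial$. Set $N=1+\iota$, so that $N^2=0$, and let $\widehat X=\ker N/\im N$. Suppose that $\partial(\ker N)\subset\im N$. Then we can define an additive map $\delta:\widehat X^i\to\widehat X^{i+2}$ by
\[
\delta[a]=[\partial b],\qquad\text{where }Nb=\partial a.
\]
Indeed, $N\partial b=0$. Changing $b$ by an element of $\ker N$ changes $\partial b$ by an element of $\im N$. If $a=Nc$, we may take $b=\partial c$.

\begin{Lemma}\label{tate}
Suppose that $H^i(X)=0$ for $i\le p$, and that $\ker\delta\subset\im\delta$ in all degrees less than $p$. If $w\in X^p$ satisfies $\partial w=0$ and $Nw=0$, then $[w]\in\im\delta$.
\end{Lemma}

\begin{proof}
By exactness, we can successively choose $\eta_l\in X^{p-l}$ with $\partial\eta_1=w$ and $\partial\eta_{l+1}=N\eta_l$. Since $X$ vanishes in negative degrees, there is such a sequence $\eta_1,\dots,\eta_i$ with $i\ge2$ and $N\eta_i=0$. Choose one for which $i\ge2$ is as small as possible. By definition, $\delta[\eta_i]=[\partial\eta_{i-1}]$.

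Suppose that $i\ge3$. Then $\delta[\eta_i]=[N\eta_{i-2}]=0$, so $[\eta_i]\in\im\delta$. Thus $\eta_i=\partial b+Nc$ for some $b$ and $c$, and $N\eta_{i-1}=\partial\eta_i=N\partial c$. The sequence $\eta_1,\dots,\eta_{i-2},\eta_{i-1}+\partial c$ is shorter and has the required properties, a contradiction. Hence $i=2$ and $[w]=\delta[\eta_2]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}]
We use induction on $q$, and for fixed $q$ on $j$. Let $X=C(\Sigma,V\otimes V)$, and let $\iota$ interchange the two copies of $V$.

Since $K$ is perfect of characteristic two, the rule $m\otimes a\mapsto[m\otimes a\otimes a]$, for monomials $m$, defines an additive bijection $K[\Sigma]\otimes V\to\widehat X$. We have
\[
\partial(m\otimes a\otimes a)=Nb,\qquad\text{where }b=\sum_vx_vm\otimes y_va\otimes a.
\]
Hence $\partial(\ker N)\subset\im N$. Moreover,
\[
\partial b=\sum_{u,v}x_ux_vm\otimes y_uy_va\otimes a+\sum_{u,v}x_ux_vm\otimes y_va\otimes y_ua.
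\]
The first sum is zero, and the terms with $u\ne v$ in the second add up to an element of $\im N$. Under our bijection, therefore,
\[
\delta=\sum_vx_v^2\otimes y_v.
\]
Each nonzero monomial of $K[\Sigma]$ is uniquely of the form $x_\tau m^2$, where $\tau\in\Sigma$ and $m$ is a nonzero monomial of $K[\st\tau]$. This gives a decomposition of complexes
\begin{equation}\label{frob}
(\widehat X,\delta)\cong\bigoplus_{\tau\in\Sigma}C(\st\tau,V),
\end{equation}
in which degree $i$ of the summand for $\tau$ lies in $\widehat X^{|\tau|+2i}$.

Let $2j<q$. We check the hypotheses of Lemma \ref{tate} for $p=2j$. The first is Lemma \ref{square}. For the second, suppose that $|\tau|+2i<2j$. If $\tau=\emptyset$, then $H^i(\Sigma,V)=0$ by induction on $j$. If $\tau\ne\emptyset$, then $2i<q-|\tau|$. Hence $H^i(\st\tau,V)\cong H^i(\lk\tau,y_\tau V)=0$ by Lemmas \ref{link} and \ref{reduce} and by induction on $q$.

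Now let $z=\sum_mm\otimes a_m$ be a cocycle of degree $j$ in $C(\Sigma,V)$. Its square
\[
w=\sum_{m,m'}mm'\otimes a_m\otimes a_{m'}\in X^{2j}
\]
satisfies $\partial w=0$ and $Nw=0$. The class $[w]$ is $\sum_mm^2\otimes a_m$, which is the element $z$ of the summand $\tau=\emptyset$ of \eqref{frob}. By Lemma \ref{tate}, it lies in $\im\delta$. Projecting to that summand shows that $z$ is a coboundary.
\end{proof}

\section{$\gamma$-positivity of flag spheres and Gorenstein polytopes}\label{sec:gamma}

In this section, we turn Theorem \ref{vanish} into inequalities. If $\Sigma$ is an $\FF_2$-homology $(q-1)$-sphere, then the Dehn--Sommerville relations allow us to write
\[
h(\Sigma,x)=\sum_j\gamma_j(\Sigma)\,x^j(1+x)^{q-2j}.
\]
We have $\gamma_0(\Sigma)=1$, and we set $\gamma_j(\Sigma)=0$ for $2j>q$. The following identity is known; compare \cite{GJ}.

\begin{Lemma}\label{sum}
For all $j\ge0$, summing over the vertices of $\Sigma$, we have
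\[
\sum_{v}\gamma_j(\lk v)=(j+1)\gamma_{j+1}(\Sigma)+2(q-2j)\gamma_j(\Sigma).
\]
\end{Lemma}

\begin{proof}
The definition of the $h$-polynomial gives $\sum_vh(\lk v,x)=qh(\Sigma,x)+(1-x)h'(\Sigma,x)$. The operator $q+(1-x)\frac{d}{dx}$ sends $x^j(1+x)^{q-2j}$ to
\[
j\,x^{j-1}(1+x)^{q-2j+1}+2(q-2j)\,x^j(1+x)^{q-2j-1}.\qedhere
\]
\end{proof}

Let $D=D(G)$. A \emph{sheaf} $\Fc$ on $\Sigma$ consists of a finite-dimensional right $D$-vector space $\Fc(\sigma)$ for each face $\sigma$, together with compatible linear maps $\Fc(\sigma)\to\Fc(\tau)$ for $\sigma\subset\tau$. We denote these maps by $f\mapsto f|_\tau$.

For a face $\sigma$, let $C_\sigma(\Fc)=\bigoplus_{\tau\supset\sigma}\Fc(\tau)$, where $\Fc(\tau)$ has degree $|\tau\setminus\sigma|$. The differential is the sum of the maps $\Fc(\tau)\to\Fc(\tau\cup v)$ for $v\notin\tau$. No signs are needed in characteristic two. Write $H^i_\sigma(\Fc)$ for the cohomology. In particular, $H^0_\sigma(\Fc)$ consists of the elements of $\Fc(\sigma)$ which restrict to zero on all larger faces.

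\begin{Proposition}\label{derive}
Let $e\ge1$. Suppose that $\Fc(\sigma)=0$ for $|\sigma|>e$, and that $H^i_\sigma(\Fc)=0$ for $2i<e-|\sigma|$. Then there is a sheaf $\Fc'$ such that $H^i_\sigma(\Fc')=0$ for $2i<e-2-|\sigma|$ and
\[
\dim\Fc'(\sigma)=\sum_{v\in\lk\sigma}\dim\Fc(\sigma\cup v)-(e-|\sigma|)\dim\Fc(\sigma)
\]
for all faces $\sigma$. The sum is over the vertices of the link.
\end{Proposition}

\begin{proof}
For a vertex $v$, define a sheaf $\Lc_v$ by $\Lc_v(\sigma)=\Fc(\sigma\cup v)$ if $\sigma\cup v\in\Sigma$, and $\Lc_v(\sigma)=0$ otherwise. Let $\Lc=\bigoplus_v\Lc_v$. Choose distinct elements $c_v\in K$, and define a morphism $\alpha:\Fc^e\to\Lc$ by
\[
\alpha_\sigma(f_1,\dots,f_e)=\Bigl(\sum_{i=1}^ec_v^{\,i-1}f_i|_{\sigma\cup v}\Bigr)_v.
\]

We show that $\alpha_\sigma$ is injective by descending induction on $|\sigma|$. If $|\sigma|>e$, then its source is zero. If $|\sigma|=e$, then the components with $v\in\sigma$ are given by an invertible Vandermonde matrix. Let $|\sigma|<e$ and $f\in\ker\alpha_\sigma$. The restriction of $f$ to any larger face $\tau$ lies in $\ker\alpha_\tau=0$. Hence $f\in H^0_\sigma(\Fc)^e=0$.

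Let $\Fc'$ be the cokernel of $\alpha$. Since
\[
\dim\Lc(\sigma)=|\sigma|\dim\Fc(\sigma)+\sum_{v\in\lk\sigma}\dim\Fc(\sigma\cup v),
\]
the dimension formula follows.

If $v\in\sigma$, then $C_\sigma(\Lc_v)=C_\sigma(\Fc)$. If $v\notin\sigma$, then $C_\sigma(\Lc_v)$ is zero or the mapping cone of an identity map, so it is acyclic. Thus $H^i_\sigma(\Lc)=H^i_\sigma(\Fc)^{|\sigma|}$, and $\alpha$ acts on cohomology by the matrix $(c_v^{\,l-1})_{v\in\sigma,\,1\le l\le e}$. For $|\sigma|\le e$, this matrix has rank $|\sigma|$. The long exact sequence then gives
\[
H^i_\sigma(\Fc')\cong H^{i+1}_\sigma(\Fc)^{e-|\sigma|},
\]
which vanishes for $2(i+1)<e-|\sigma|$. For $|\sigma|>e$ there is nothing to prove.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sphere}]
Let $\Sigma$ be a flag $\FF_2$-homology $(q-1)$-sphere on $[n]$. For $0\le j\le q/2$, we construct a sheaf $\Fc_j$ such that, for all faces $\sigma$,
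\begin{itemize}
\item[(i)] $\dim_D\Fc_j(\sigma)=2^{\,n-|\sigma|-j}\,j!\,\gamma_j(\lk\sigma)$;
\item[(ii)] $H^i_\sigma(\Fc_j)=0$ for $2i<q-2j-|\sigma|$.
\end{itemize}
Taking $\sigma=\emptyset$ in (i) then gives $\gamma_j(\Sigma)\ge0$.

Let $V$ be the module of Example \ref{basic}. Set $\Fc_0(\sigma)=y_\sigma V$, where $\Fc_0(\sigma)\to\Fc_0(\tau)$ is multiplication by $y_{\tau\setminus\sigma}$. Lemma \ref{link} gives (i). By Lemma \ref{reduce} (b), applied to $\lk\sigma$ and $y_\sigma V$, we have $H^i_\sigma(\Fc_0)\cong H^i(\lk\sigma,y_\sigma V)$. Hence (ii) follows from Theorem \ref{vanish}.

Suppose that $\Fc_j$ has been constructed and that $e=q-2j\ge2$. By (i), we have $\Fc_j(\sigma)=0$ for $|\sigma|>e$. Let $\Fc_{j+1}$ be the sheaf $\Fc_j'$ of Proposition \ref{derive}. It satisfies (ii), and
\[
\dim\Fc_{j+1}(\sigma)=2^{\,n-|\sigma|-j-1}j!\Bigl(\sum_{v\in\lk\sigma}\gamma_j(\lk(\sigma\cup v))-2(q-|\sigma|-2j)\gamma_j(\lk\sigma)\Bigr).
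\]
By Lemma \ref{sum} for $\lk\sigma$, the expression in parentheses equals $(j+1)\gamma_{j+1}(\lk\sigma)$. This proves (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Delta$ be a flag unimodular triangulation of $\Pc$. For $\tau\in\Tc_k$, the link of $\tau$ is a flag sphere of dimension $s-2k-1$. By Theorem \ref{decomp}, the coefficient of $x^j(1+x)^{s-2j}$ in $h^*(\Pc,x)$ is
\begin{equation}\label{gammaP}
\gamma_j(\Pc)=\sum_{k=0}^j\ \sum_{\tau\in\Tc_k}\gamma_{j-k}(\lk\tau).
\end{equation}
Every term is nonnegative by Theorem \ref{sphere}. The last assertion follows because, under its hypotheses, a squarefree quadratic initial ideal defines a flag unimodular triangulation \cite[Chapter 8]{Stu}.
\end{proof}

Formula \eqref{gammaP} gives the explicit bound $\gamma_j(\Pc)\ge|\Tc_j|$. If $s$ is even, it also gives the Charney--Davis inequality $(-1)^{s/2}h^*(\Pc,-1)\ge0$.

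We now apply Theorem \ref{main} to polytopes arising from graphs.

\begin{Corollary}\label{appl}
The following polynomials are $\gamma$-positive:
\begin{itemize}
\item[(a)] the interior polynomial of a connected chordal bipartite graph, whenever it is palindromic;
\item[(b)] the $h^*$-polynomial of the stable set polytope of a perfectly orderable graph whose maximal cliques all have the same size;
\item[(c)] the $h^*$-polynomial of the polytope of unit flows in an acyclic directed graph with one source and one sink, whenever this polytope is Gorenstein.
\end{itemize}
\end{Corollary}

\begin{proof}
(a) The interior polynomial is the $h^*$-polynomial of the edge polytope \cite{KP}, so this polytope is Gorenstein. It has a flag unimodular triangulation by \cite{OH1}.

(b) The polytope is Gorenstein by \cite{OH2}, and its toric ideal has a squarefree quadratic initial ideal by \cite{OST}.

(c) The triangulations constructed in \cite{DKK} are flag and unimodular.
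\end{proof}

Theorem \ref{main} is also an obstruction to the existence of triangulations. For instance, the symmetric edge polytopes of \cite{Fe1} have no flag unimodular triangulation, regular or not.

\begin{Remark}
Neither hypothesis of Theorem \ref{main} can be dropped. The reflexive triangle with vertices $(1,0)$, $(0,1)$, $(-1,-1)$ has a unimodular triangulation, and its $h^*$-polynomial is $(1+x)^2-x$. Without the Gorenstein property, a polytope with a flag regular unimodular triangulation can fail even to have a unimodal $h^*$-polynomial \cite{Fe2}.

The conclusion cannot be strengthened to real-rootedness, by the example in \cite{OT} arising from Stembridge's poset. Nor does it extend to all Koszul Gorenstein algebras \cite{DV}. Finally, our proof realizes a positive multiple of each $\gamma_j(\lk\tau)$ as a dimension. It does not give a counting interpretation such as the one by matchings which \cite{OT} provides for $\Bc_G$.
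\end{Remark}

\end{document}
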